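\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathsf e}
\newcommand{\lap}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pe}{Pe}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Pearcey profile for the Schr\"odinger-Poisson system]{Pearcey profile at the first caustic\\ for the Schr\"odinger-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the behavior of the three-dimensional semiclassical Schr\"odinger-Poisson system at its first caustic. The data are WKB states, the coupling is of order one and has either sign, and no symmetry is assumed. Earlier justifications of the WKB method stop a fixed time before the limiting pressureless Euler-Poisson flow breaks down. When the breakdown, at time $T$, is of cusp type, we prove that the WKB approximation holds until $T-\ve^{1/2-\nu}$ for every $\nu>0$. On the time scale $\ve^{1/2}$ before and after $T$, the wave function is given, in modulus and phase, by the Pearcey integral. The peak density is of exact order $\ve^{-1/2}$, and vacuum points appear just after $T$. We also show that breakdown of cusp type occurs for a nonempty open set of data.

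\noindent{\it Keywords}: Schr\"odinger-Poisson system; Semiclassical limit; Caustic; Shell crossing; Pearcey integral
\end{abstract}

\maketitle

\section{Introduction}
We consider the Schr\"odinger-Poisson system in the semiclassical scaling:
\begin{subequations}\label{SP}
\begin{align}
&i\ve\partial_t\psi^\ve=-\tfrac{\ve^2}{2}\Delta\psi^\ve+V^\ve\psi^\ve,\\
&\Delta V^\ve=\kappa(t)(|\psi^\ve|^2-1),\qquad \textstyle\int V^\ve\,dx=0,\\
&\psi^\ve(0,x)=a_0(x)e^{iS_0(x)/\ve},
\end{align}
\end{subequations}
where $x\in\T^3=\R^3/\mathbb Z^3$ and $\ve>0$ is small. The functions $\kappa$, $a_0$, $S_0$ are real, smooth and independent of $\ve$, with $a_0>0$ and $\int a_0^2=1$. For each $\ve$ there is a unique global smooth solution. If $\kappa<0$, the system describes electrons in a uniform ion background. If $\kappa>0$, it describes self-gravitating wave dark matter, and the time dependence of $\kappa$ accounts for cosmic expansion; see \cite{WK,GU}.

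The formal limit of \eqref{SP} is the pressureless Euler-Poisson system
\begin{equation}\label{EP}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_tS+\tfrac12|u|^2+V=0,\qquad u=\nabla S,\qquad \Delta V=\kappa(\rho-1),
\end{equation}
with $\int V=0$ and $(\rho,S)(0)=(a_0^2,S_0)$. Its particle paths can cross at a finite time $T$, and then $\rho$ becomes unbounded. This event is called the first caustic, or shell crossing.

A basic question is what $\psi^\ve$ looks like at that time. On compact subintervals of $[0,T)$, convergence to \eqref{EP} and the WKB approximation $\psi^\ve\approx\sqrt\rho\,e^{iS/\ve}$ have been justified in various settings \cite{Z,LT,AC,CM,Ma}. The results that go past $T$ concern weak limits of Wigner transforms, for mixed states \cite{LP,MM} or in one dimension \cite{ZZM}. They give no pointwise information on $\psi^\ve$. Passage through a focus has been described when the nonlinearity is weakened by a power of $\ve$; see \cite{C2}. When the nonlinearity is of order one, it determines the rays and the caustic themselves. For local nonlinearities, the behavior at the breaking time is posed as an open problem in \cite{C1} and is the subject of the Painlev\'e conjectures of \cite{DGKM}. Those conjectures do not apply to \eqref{EP}, whose characteristic speeds coincide.

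For \eqref{SP}, the physics literature predicts the cusp diffraction pattern of linear optics. Gough and Uhlemann \cite{GU} derive this pattern for the free equation in one dimension and argue that it is a universal feature of the onset of multi-streaming. See also \cite{PMO} for a related model with a smooth interaction. To our knowledge, the prediction has not been proved for \eqref{SP} with $\kappa\ne0$ in any dimension.

In this paper we prove it in three dimensions. The linear theory of caustics \cite{D} does not apply, because the Hessian of $V$ blows up at the caustic and $V^\ve$ depends on the interference pattern that we want to find. Moreover, an error in $|\psi^\ve|^2$ acts back on $\psi^\ve$ with a factor $\ve^{-1}$.

\subsection{The Pearcey function}
The Pearcey function \cite{P} is the improper integral
\[
\Pe(A,B)=\int_\R e^{i(w^4+Aw^2+Bw)}\,dw,\qquad \Pe(0,0)=2\Gamma(5/4)e^{i\pi/8}.
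\]
The function $\Pe(-t/2,x)$ solves the free Schr\"odinger equation. Its stationary points satisfy $x=tw-4w^3$, which for $t<0$ defines the self-similar solution $w(t,x)$ of the Burgers equation. Accordingly, the classical length scale at time $t$ is $(T-t)^{3/2}$. It meets the diffraction length $(\ve(T-t))^{1/2}$ when $T-t\sim\ve^{1/2}$.

\subsection{Assumptions on the initial data}
Let $[0,T)$ be the maximal interval of existence of the smooth solution of \eqref{EP}. Define the flow and its Jacobian by
\[
\dot X(t,q)=u(t,X(t,q)),\qquad X(0,q)=q,\qquad J=\det DX .
\]
Then $\ddot X=-\nabla V\circ X$ and $\rho\circ X=a_0^2/J$. We regard $X$ as a map of $\R^3$, and its norms are those of the periodic function $X-q$. We say that $(a_0,S_0,\kappa)$ has a \emph{cusp crossing} if $T<\infty$ and the following hold:
\begin{enumerate}
\item[(A1)] $X$ and $\dot X$ extend to continuous maps $[0,T]\to C^3$, and $J(T,\cdot)$ has a zero;
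\item[(A2)] at every zero $q_*$ of $J(T,\cdot)$, we have $\dot J(T,q_*)<0$, and $\nabla^2J(T,q_*)$ is positive definite on $\ker DX(T,q_*)$.
\end{enumerate}
Since $\dot J=\operatorname{tr}(D\dot X\adj DX)$, this kernel is a line. The definition describes the birth of a pancake in the sense of \cite{ASZ}, and it involves only the classical flow. Theorem~\ref{thm-open} shows that it is an open condition. It holds for generic large initial velocities, and for all small three-dimensional perturbations of a nondegenerate planar collapse.

Fix a zero $q_*$, and let $n$ be a unit normal to the range of $DX(T,q_*)$. Evaluating at $(T,q_*)$, set
\begin{equation}\label{const}
\lambda=-\dot J,\qquad \ee=-\lambda^{-1}(\adj DX)n,\qquad H=\nabla^2J,\qquad \mu=\frac{H(\ee,\ee)}{24\lambda}.
\end{equation}
The vector $\ee$ spans $\ker DX$, so $\mu>0$.

We will see that $V\in C^{1,1/3}([0,T]\times\T^3)$; in particular $S$ is continuous up to $T$. We extend $V$ in this class by $V(t)=2V(T)-V(2T-t)$ for $T<t\le 2T$. For a label $q$, put $v=\dot X(T,q)$ and define
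\begin{align*}
\gamma_q(t)&=X(T,q)+(t-T)v,\\
\Theta_q(t,x)&=S(T,X(T,q))+v\cdot(x-X(T,q))-\tfrac12(t-T)|v|^2-\int_T^tV(t',\gamma_q(t'))\,dt'.
\end{align*}
These functions do not depend on $\ve$.

\begin{theorem}\label{main}
There is an absolute constant $\delta\in(0,1/2)$ with the following property. Suppose that $(a_0,S_0,\kappa)$ has a cusp crossing. Let $q_*$ be a zero of $J(T,\cdot)$, and let $0<\nu<1/2$ and $K\ge1$. Then there is $C>0$ such that the following hold for all small $\ve$.
\begin{enumerate}[(i)]
\item For $0\le t\le T-\ve^{1/2-\nu}$,
\[
\big|\psi^\ve-\sqrt\rho\,e^{iS/\ve}\big|\le \frac{C\ve}{(T-t)^2}\sqrt\rho .
\]
\item On $[0,T+\ve^{1/2-\delta}]\times\T^3$,
\[
C^{-1}\ve^{-1/2}\le\max|\psi^\ve|^2\le C\ve^{-1/2},\qquad \max|V^\ve-V|\le\ve^{3/5}.
\]
\item Let $|\hat t|,|\hat x|,|\hat q|\le K$ and $H(\hat q,\ee)=0$. Put
\[
q=q_*+\ve^{1/4}\hat q,\qquad t=T+\ve^{1/2}\hat t,\qquad x=\gamma_q(t)+\ve^{3/4}\hat x.
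\]
Then
\begin{equation}\label{pearcey}
\left|\ve^{1/4}e^{-i\Theta_q(t,x)/\ve}\psi^\ve(t,x)-\frac{a_0(q_*)e^{-i\pi/4}}{\sqrt{2\pi\lambda}\,\mu^{1/4}}
\Pe\left(\frac{H(\hat q,\hat q)-2\lambda\hat t}{4\lambda\mu^{1/2}},\frac{n\cdot\hat x}{\mu^{1/4}}\right)\right|\le C\ve^{\delta/4}.
\end{equation}
\item The function $\psi^\ve$ has a zero at some time in $(T,T+C\ve^{1/2}]$. If $H$ has rank at least two, then at some time in this interval there is a closed curve in space on which $\psi^\ve\neq0$ and along which the velocity $\ve\operatorname{Im}(\nabla\psi^\ve/\psi^\ve)$ has circulation $2\pi\ve$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{main} in Subsection~\ref{sec-proof}. Formula \eqref{pearcey} covers a curved disc of radius $\ve^{1/4}$ and thickness $\ve^{3/4}$, on both sides of the crossing time. At its center it gives
\[
\lim_{\ve\to0}\ve^{1/2}|\psi^\ve(T,X(T,q_*))|^2=\frac{2\Gamma(5/4)^2a_0(q_*)^2}{\pi\lambda\sqrt\mu}.
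\]
The interaction determines $T$, $\Theta_q$ and the constants \eqref{const}, but it has no effect on the shape of the profile. Since $H$ may be degenerate, the theorem contains the one- and two-dimensional problems. It does not treat crossings that violate (A2), or times a fixed distance beyond $T$.

The proof has two stages. Up to time $T-\ve^{1/2-\delta}$ we use Grenier's formulation \cite{G} and an expansion to high order, in norms adapted to the length $(T-t)^{3/2}$. Estimates at this scale that treat the Poisson force as a lower order term appear in \cite{BKK} for one-dimensional cold ions, following \cite{BSV}. Expansions up to a preshock are used in \cite{CG} for the viscous Burgers equation. In the remaining time we propagate a pointwise bound on a wave packet transform of $\psi^\ve$; for this tool in linear problems see \cite{Gr,KKI}. Our weight follows the classical density closely enough to show that a ball of radius $R$ carries mass at most about $R^{7/3}$. The force therefore stays almost bounded. Over such a short time, it changes $\psi^\ve$ to leading order only by a phase, which we then compute.

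\emph{Outline of the paper:} Section~\ref{sec-est} sets up the bootstrap argument and deduces Theorem~\ref{main}. Section~\ref{sec-close} closes the bootstrap. Section~\ref{sec-wkb} proves the WKB estimate. Section~\ref{sec-ep}, which is independent of the others, concerns the classical flow. The Appendix evaluates the oscillatory integrals.

\section{Uniform estimates near the caustic}\label{sec-est}
In Sections~\ref{sec-est}--\ref{sec-wkb} and in the Appendix, data with a cusp crossing are fixed. Constants in $\lesssim$ may depend on the data and on the number of derivatives, but not on $t$ or $\ve$. Functions on $\T^3$ are viewed as periodic functions on $\R^3$. We write $\Delta^{-1}f=G*f$ for the mean-zero solution of $\Delta w=f-\int f$. Near the origin, $G+(4\pi|x|)^{-1}$ is smooth. We put $\jb{x}=(1+|x|^2)^{1/2}$ and $\wh f(p)=\int fe^{-ip\cdot x}dx$.

\subsection{Preliminary estimates}
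Set
\[
\tau=T-t,\qquad \ell=\tau^{3/2},\qquad a=\sqrt\rho,\qquad Y_{t',t}=X(t')\circ X(t)^{-1},\qquad
\|f\|_{\mathcal M}=\sup_{x,\,R\le1}R^{-7/3}\int_{B(x,R)}|f| .
\]
By Lemma~\ref{lem-nbhd} and Proposition~\ref{prop-smooth}, the maps $X,\dot X,\ddot X$ are bounded in every $C^k$ on $[0,T)$, and
\begin{equation}\label{geom}
J\gtrsim\tau,\qquad |\adj DX|\gtrsim1,\qquad \min\{|q-q'|,1\}\lesssim|X(t,q)-X(t,q')|^{1/3}.
\end{equation}
By the second bound, every label has a neighborhood of fixed size on which, after a cyclic relabeling of the $x$-axes and for a suitable $j$ and sign,
\begin{equation}\label{chart}
z=(z_1,z')=(\pm q_j,X_2,X_3)
\end{equation}
is a chart with $\det Dz\gtrsim1$. In this chart $X=(Z(z),z')$ and $\partial_{z_1}Z=J/\det Dz$.

\begin{lemma}\label{lem-cl}
For $0\le t'\le t<T$ and $k\ge0$,
\begin{gather}
1\lesssim a\lesssim\tau^{-1/2},\qquad |\nabla^ka|\lesssim a\ell^{-k},\qquad |\nabla^{k+1}u|\lesssim\tau^{-1}\ell^{-k},\label{symb}\\
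|\nabla^kDY_{t',t}|\lesssim\frac{\tau(t')}{\tau(t)}\ell(t)^{-k},\qquad |DY_{t,t'}|\lesssim1,\label{Ybd}\\
|u(t,x)-u(t,x')|+\Big|\frac1{a(t,x)}-\frac1{a(t,x')}\Big|\lesssim|x-x'|^{1/3},\qquad \|\rho(t)\|_{\mathcal M}\lesssim1.\label{hold}
\end{gather}
\end{lemma}
\begin{proof}
Since $J\ge0$ is bounded in $C^2$, we have $|\nabla J|\lesssim J^{1/2}$. Say that $f(t,q)$ has order $c$ if $|\nabla_q^kf|\lesssim J^{c-k/2}$ for all $k$. Then $J^c$ has order $c$, functions bounded in every $C^k$ have order $0$, and orders add under products. The operator $\nabla_x=J^{-1}(\adj DX)^T\nabla_q$ lowers the order by $3/2$. Now \eqref{symb} and \eqref{Ybd} follow from $J\gtrsim\tau$ and the formulas, written in the label $q$,
\[
a=a_0J^{-1/2},\qquad Du=J^{-1}D\dot X\adj DX,\qquad DY_{t_1,t_2}=I+(DX(t_1)-DX(t_2))DX(t_2)^{-1}.
\]
The functions $\dot X$ and $J^{1/2}/a_0$ are periodic and Lipschitz in $q$, so \eqref{geom} gives the H\"older bounds. For small $R$, the preimage under $X$ of a ball of radius $R$ has diameter $O(R^{1/3})$. It lies in one chart \eqref{chart}, where $z'$ ranges over a disc of radius $R$. Its volume is therefore $O(R^{7/3})$.
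\end{proof}

\begin{lemma}\label{lem-pot}
We have $\||\nabla G|*|f|\|_{L^\infty}\lesssim\|f\|_{\mathcal M}$. Suppose further that smooth functions on $I\times\T^3$, with $I$ an interval, satisfy
\[
\partial_t\varrho+\dv j=0,\qquad \partial_tj+\dv\Pi=f,\qquad \|(\varrho,j,\Pi,f)(t)\|_{\mathcal M}\le L.
\]
Then $\|\Delta^{-1}\varrho\|_{C^{1,1/3}(I\times\T^3)}\lesssim L$.
\end{lemma}
\begin{proof}
The first bound follows by summing over dyadic shells. The first derivatives of $\Delta^{-1}\varrho$ are $\nabla G*\varrho$ and $-\nabla G*j$. Split $\nabla G$ with a smooth cutoff at radius $R$. The inner part contributes $O(LR^{1/3})$. By the two conservation laws, the contribution of the outer part has $(t,x)$-gradient $O(LR^{-2/3})$. Take $R$ equal to the distance between the two points being compared.
\end{proof}

With $\varrho=\rho$, $j=\rho u$, $\Pi=\rho u\otimes u$ and $f=-\rho\nabla V$, we obtain $V\in C^{1,1/3}([0,T]\times\T^3)$.

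For a function at time $t$, let $\|f\|_k$ be the $C^{k,1/2}(\R^3)$ norm of $y\mapsto f(t,\ell(t)y)$. The next result is proved in Section~\ref{sec-wkb}.

\begin{proposition}\label{prop-wkb}
Let $0<\nu<1/2$ and $k\ge0$. For small $\ve$ and $0\le t\le T-\ve^{1/2-\nu}$,
\[
\psi^\ve=ae^{iS/\ve}(1+r),\qquad \|r\|_k\lesssim\ve\tau^{-2},\qquad \|V^\ve-V\|_{L^\infty}\lesssim\ve^2\tau^{-5/2}.
\]
\end{proposition}

\subsection{Inner variables}
Let
\[
h=\ve^{1/4},\qquad M=\ve^{-\delta},\qquad t_0=T-Mh^2 .
\]
We write $A\lap B$, or $A=O^*(B)$, if $|A|\le M^CB$ for all small $\ve$, where $C$ is an absolute constant independent of $\delta$. Constants that depend on the data are absorbed, since $M\to\infty$. Only finitely many exponents $C$ occur. We fix $\delta$ so small that $M^{C+1}h^{1/5}\le1$ for all of them.

For $0\le s\le2M$ and $y\in\R^3$, define
\[
\Psi(s,y)=h\,\psi^\ve(t_0+h^2s,h^3y),\qquad W(s,y)=h^{-2}V^\ve(t_0+h^2s,h^3y).
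\]
Then
\begin{equation}\label{inner}
i\partial_s\Psi=-\tfrac12\Delta\Psi+W\Psi,\qquad \Delta W=\kappa(h^2|\Psi|^2-h^4).
\end{equation}
Put $\alpha(y)=ha(t_0,h^3y)$, $\Sigma(y)=\ve^{-1}S(t_0,h^3y)$ and $U=\nabla\Sigma$. By Lemma~\ref{lem-cl} and Proposition~\ref{prop-wkb}, we have $\Psi(0)=\alpha e^{i\Sigma}(1+r_0)$, where
\begin{gather}
\alpha\lesssim M^{-1/2},\quad |\nabla^k\alpha|\lesssim\alpha M^{-3k/2},\quad |\nabla^{k+1}U|\lesssim M^{-1-3k/2},\quad |\nabla^kr_0|\lesssim M^{-2-3k/2},\label{data1}\\
|U(y)-U(y')|\lesssim|y-y'|^{1/3},\qquad \alpha(y')\lesssim\alpha(y)\jb{y-y'}^{1/3}.\label{data2}
\end{gather}
We shall compare $\Psi$ with the free wave $\Psi_f(s)=e^{is\Delta/2}\Psi(0)$.

\subsection{Bootstrap argument}
We use the phase space weight
\[
m(s,y,p)=\alpha(y-sp)\jb{p-U(y-sp)}^{-6},
\]
which is constant along free trajectories. As $U$ is bounded and continuous, Brouwer's theorem provides, for each $(s,y)$, a vector $P=P(s,y)$ with $P=U(y-sP)$. We choose one such vector and set $\beta(s,y)=\alpha(y-sP)$.

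\begin{lemma}\label{lem-weight}
For $0\le s\le2M$,
\begin{gather}
m(s,y',p)\lesssim\jb{y-y'}^{7/3}m(s,y,p),\label{w1}\\
\beta\jb{p-P}^{-19/3}\lap m(s,y,p)\lap\beta\jb{p-P}^{-17/3},\label{w2}\\
\int\jb{\xi}^{-7}m(s,y,p-\xi)\,d\xi\lap m(s,y,p).\label{w3}
\end{gather}
Moreover, if $f$ is continuous and $|f(h^3y)|\le h^{-2}\beta(s,y)^2$ for all $y$, then $\|f\|_{\mathcal M}\lap1$.
\end{lemma}
\begin{proof}
Estimate \eqref{w1} follows from \eqref{data2}. Also $|U(y-sp)-P|\le C(M|p-P|)^{1/3}\le\frac12|p-P|+C'M^{1/2}$. Hence
\begin{equation}\label{w0}
\jb{p-P}\lap\jb{p-U(y-sp)}\lap\jb{p-P},
\end{equation}
and \eqref{data2} gives \eqref{w2}.

In \eqref{w3}, the region $|\xi|\ge|p-P|/2$ contributes $O^*(\beta\jb{p-P}^{-7})=O^*(m)$, by \eqref{w2}. In the remaining region, \eqref{w0} and \eqref{data2} give $m(s,y,p-\xi)\lap\jb\xi^{1/3}m(s,y,p)$.

For the last assertion, balls of radius at most $h^3$ are handled by $\beta\lesssim1$. Let $1\le R\le h^{-3}$ and $|y-y_1|\le R$. The equation for $P$ and \eqref{data2} give $|P(s,y)-P(s,y_1)|\lesssim R^{1/3}+M^{1/2}$. So $|p-P(s,y)|\le1$ implies that $y-sp$ lies in $B'=B(y_1-sP(s,y_1),M^2R)$. By \eqref{w2},
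\[
\beta(s,y)^2\lap\int m(s,y,p)^2\,1_{B'}(y-sp)\,dp .
\]
The integral of the right side in $y$ is a constant times $\int_{B'}\alpha^2$, which is $O^*(R^{7/3})$ by \eqref{hold}. Thus the integral of $|f|$ over $B(h^3y_1,h^3R)$ is $O^*((h^3R)^{7/3})$.
\end{proof}

Fix a real $\chi\in C_c^\infty(\R^3)$ with $\int\chi^2=1$ that equals a nonzero constant near $0$. For a function $g$, write $g_y=g(\cdot-y)$ and
\[
[g]=\sup_{z,\xi}\jb z^7\jb\xi^7|\wh{\chi_zg}(\xi)|.
\]
This quantity is bounded by a Schwartz seminorm of $g$.

\begin{lemma}\label{lem-window}
Let $0\le s\le 2M$, and let $f$ be smooth and bounded. If $|\wh{\chi_yf}(p)|\le m(s,y,p)$ for all $y,p$, then $|\wh{g_yf}(p)|\lap[g]\,m(s,y,p)$.
\end{lemma}
\begin{proof}
Since $g_yf=\int(\chi_{y+z}g_y)(\chi_{y+z}f)\,dz$, the left side is at most
\[
[g]\iint\jb z^{-7}\jb\xi^{-7}m(s,y+z,p-\xi)\,d\xi\,dz.
\]
Apply \eqref{w3} and \eqref{w1}.
\end{proof}

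Given $(s,y,p)$, let $y(s')=y+(s'-s)p$. The free solution that equals $\chi_ye^{ip\cdot x}$ at time $s$ is
\begin{equation}\label{packet}
\Xi(s',x)=e^{ip\cdot x-i(s'-s)|p|^2/2}\,\big(e^{i(s'-s)\Delta/2}\chi\big)(x-y(s')).
\end{equation}
Each fixed Schwartz seminorm of $e^{i(s'-s)\Delta/2}\chi$ is $O^*(1)$. By \eqref{data1} and six integrations by parts, $|\wh{\chi_y\Psi(0)}(p)|\lesssim m(0,y,p)$. Furthermore $\wh{\chi_y\Psi_f(s)}(p)=\int\Psi(0)\overline{\Xi(0)}$. Lemma~\ref{lem-window} therefore yields an absolute constant $C_0$ such that
\begin{equation}\label{free}
|\wh{\chi_y\Psi_f(s)}(p)|\le\tfrac14M^{C_0}m(s,y,p),\qquad0\le s\le2M.
\end{equation}
Our bootstrap assumption on an interval $[0,s_1]\subset[0,2M]$ is
\begin{equation}\label{boot}
|\wh{\chi_y\Psi(s)}(p)|\le M^{C_0}m(s,y,p)\qquad\text{for all }y,p\in\R^3 .
\end{equation}

\subsection{Continuation through the caustic}
Let $\theta(s,y,p)=\int_0^sW(s',y+(s'-s)p)\,ds'$.

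\begin{proposition}\label{prop-boot}
If \eqref{boot} holds on $[0,s_1]$, then on this interval
\begin{gather}
|(h\nabla)^j\Psi|\lap\beta\quad(j=0,1,2),\qquad |\nabla W|\lap h,\label{b1}\\
\big|\wh{\chi_y\Psi(s)}(p)-e^{-i\theta(s,y,p)}\wh{\chi_y\Psi_f(s)}(p)\big|\lap h\,m(s,y,p).\label{b2}
\end{gather}
\end{proposition}

The proof occupies Section~\ref{sec-close}. By \eqref{free} and \eqref{b2}, the bound \eqref{boot} improves by a factor $1/2$. For fixed $\ve$, the function $\Psi$ is smooth and periodic and $m\ge c_\ve\jb p^{-6}$. Hence $\sup_{y,p}|\wh{\chi_y\Psi(s)}(p)|/m$ is continuous in $s$. It follows that \eqref{boot}--\eqref{b2} hold on all of $[0,2M]$.

By \eqref{b1}, $|\theta(s,y,p)-\theta(s,y,P)|\lap h|p-P|$. Fourier inversion at the point $y$, together with \eqref{b2}, \eqref{free} and \eqref{w2}, now gives
\begin{equation}\label{point}
\Psi(s,y)=e^{-i\theta(s,y,P)}\Psi_f(s,y)+O^*(h).
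\end{equation}

It remains to evaluate $\Psi_f$. For a label $q$, put $y_0=h^{-3}X(t_0,q)$, $p_0=U(y_0)$ and
\[
f_q(\eta)=\Psi(0,y_0+\eta)\,e^{-i\Sigma(y_0)-ip_0\cdot\eta}.
\]
By Galilean invariance,
\begin{equation}\label{gal}
\Psi_f(s,y_0+sp_0+\eta)=e^{i(\Sigma(y_0)+p_0\cdot\eta+s|p_0|^2/2)}\,(e^{is\Delta/2}f_q)(\eta).
\end{equation}
Suppose that $J(t_0,q)\lap h^2$. Evaluating at $(t_0,q)$, let $n_q$ be a unit eigenvector of $DX\,DX^T$ for its least eigenvalue, and put $\lambda_q=-\dot J$ and $\ee_q=-\lambda_q^{-1}(\adj DX)n_q$. Define a quartic polynomial $\phi$ by
\begin{equation}\label{phi}
\phi(0)=\phi'(0)=0,\qquad \phi''(w)=\frac{J+hw\,\nabla J\cdot\ee_q+\frac12h^2w^2\,\nabla^2J(\ee_q,\ee_q)}{\lambda_qh^2}.
\end{equation}
The following statement is proved in the Appendix.

\begin{proposition}\label{prop-free}
If $J(t_0,q)\lap h^2$, $M/2\le s\le2M$ and $|\eta|\le M$, then
\[
(e^{is\Delta/2}f_q)(\eta)=\frac{a_0(q)e^{-i\pi/4}}{\sqrt{2\pi\lambda_q}}\int_\R e^{i(\phi(w)-sw^2/2+w\,n_q\cdot\eta)}\,dw+O(M^{-1/4}),
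\]
and the main term is $O(1)$.
\end{proposition}

\subsection{Proof of Theorem~\ref{main}}\label{sec-proof}
Assertion (i) is contained in Proposition~\ref{prop-wkb}.

\emph{Step 1: the potential.} The density $|\psi^\ve|^2$ satisfies the conservation laws of Lemma~\ref{lem-pot} with
\[
j=\ve\operatorname{Im}(\overline{\psi^\ve}\nabla\psi^\ve),\qquad
\Pi=\tfrac{\ve^2}2\operatorname{Re}\big(\nabla\psi^\ve\otimes\nabla\overline{\psi^\ve}-\overline{\psi^\ve}\nabla^2\psi^\ve\big),\qquad f=-|\psi^\ve|^2\nabla V^\ve.
\]
Let $k\le2$. For $t\le t_0$ we have $|(\ve\nabla)^k\psi^\ve|\lesssim a$, by Proposition~\ref{prop-wkb} and \eqref{symb}. For $t_0\le t\le T+Mh^2$ we have $|(\ve\nabla)^k\psi^\ve|\lap h^{-1}\beta$, by \eqref{b1}. Hence \eqref{hold} and Lemmas~\ref{lem-pot} and \ref{lem-weight} show that $F=V^\ve-V$ is $O^*(1)$ in $C^{1,1/3}([0,T+Mh^2]\times\T^3)$.

For $t\le t_0$, Proposition~\ref{prop-wkb} gives $|F|\lesssim h^3$. For $t\ge t_0$, a second difference gives
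\begin{equation}\label{Vdiff}
|F(t)|\le2|F(t_0)|+|F(2t_0-t)|+O^*\big((t-t_0)^{4/3}\big)\lap h^{8/3}.
\end{equation}
Since $h^{8/3}=\ve^{2/3}$, this proves the second bound in (ii).

\emph{Step 2: the upper bound for the density.} For $T-t\ge Mh^2/2$, assertion (i) with $\nu=\delta/2$ gives $|\psi^\ve|\lesssim h^{-1}$. Now let $M/2\le s\le2M$ and $y\in\R^3$. Let $q$ be the label of $y_0=y-sP$. Then $p_0=P$ and $\beta=ha_0(q)J(t_0,q)^{-1/2}$. By \eqref{b1}, $|\Psi|\le M^{C_1}\beta$ with $C_1$ absolute. If $J(t_0,q)\ge M^{2C_1}h^2$, this gives $|\Psi(s,y)|\lesssim1$. Otherwise the same bound follows from \eqref{point}, \eqref{gal} and Proposition~\ref{prop-free} with $\eta=0$.

\emph{Step 3: the profile.} Take $q,t,x$ as in (iii). Then $s=M+\hat t$. As $\ddot X$ is bounded, $y=h^{-3}x$ equals $y_0+sp_0+\eta$ with $\eta=\hat x+O^*(h)$. The least eigenvalue of $DX\,DX^T$ is simple near $(T,q_*)$. So, with the right sign of $n_q$, we have $(\lambda_q,n_q,\ee_q)=(\lambda,n,\ee)+O^*(h)$.

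Both $J$ and $\nabla J$ vanish at $(T,q_*)$, and $H(\hat q,\ee)=0$. Taylor's formula gives $J(t_0,q)\lap h^2$ and, up to errors $O^*(h)$ in the coefficients,
\[
\phi(w)-\frac{sw^2}2+w\,n_q\cdot\eta=\mu w^4+\frac{H(\hat q,\hat q)-2\lambda\hat t}{4\lambda}w^2+w\,n\cdot\hat x .
\]
The integral in Proposition~\ref{prop-free} depends smoothly on these coefficients, as one sees by rotating the contour through the angle $\pi/8$. Thus $(e^{is\Delta/2}f_q)(\eta)$ equals the Pearcey term in \eqref{pearcey} up to $O(M^{-1/4})$.

We next identify the phase. For $t_0\le t_1\le T$, let $X_1=X(t_1,q)$, $v_1=\dot X(t_1,q)$ and
\[
\Theta(t_1)=S(t_1,X_1)+v_1\cdot(x-X_1)-\tfrac12(t-t_1)|v_1|^2-\int_{t_1}^tV(t',\gamma_q(t'))\,dt' .
\]
By \eqref{w0} and \eqref{data2}, $|P-p_0|\lap1$. In the original variables, the ray that defines $\theta(s,y,P)$ therefore stays within $O^*(h^3)$ of $\gamma_q$. Using \eqref{Vdiff}, we get
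\[
\Sigma(y_0)+p_0\cdot\eta+\tfrac s2|p_0|^2-\theta(s,y,P)=\ve^{-1}\Theta(t_0)+O^*(h^{2/3}).
\]
Since $\frac{d}{dt_1}S(t_1,X_1)=\frac12|v_1|^2-V(t_1,X_1)$, we have
\[
\Theta'(t_1)=\dot v_1\cdot\big(x-X_1-(t-t_1)v_1\big)+V(t_1,\gamma_q(t_1))-V(t_1,X_1)=O^*(h^3).
\]
Hence $\Theta(t_0)=\Theta(T)+O^*(\ve h)$, and $\Theta(T)=\Theta_q(t,x)$. With \eqref{point} and \eqref{gal}, this proves (iii). The lower bound in (ii) follows from $\Pe(0,0)\ne0$.

\emph{Step 4: zeros and vortices.} Let $D$ be the disc given by Lemma~\ref{lem-zero}. For $(A,B)\in D$, take $\hat q=0$, $\hat t=-2\mu^{1/2}A>0$ and $\hat x=\mu^{1/4}Bn$. The phase $\Theta_q$ is a continuous real function on $D$. By (iii) with a suitable $K$, the function $\psi^\ve$ has winding number $\pm1$ along $\partial D$ for small $\ve$. It therefore vanishes at a point of $D$.

If $H\ge0$ has rank at least two, choose $\hat q_1$ with $H(\hat q_1,\ee)=0$ and $H(\hat q_1,\hat q_1)=2\lambda$. Fix $\hat t>2\mu^{1/2}\max_D|A|$, and take $\hat q=(\hat t+2\mu^{1/2}A)^{1/2}\hat q_1$ and $\hat x=\mu^{1/4}Bn$. Now $\partial D$ parametrizes a closed curve at a fixed time, along which $\psi^\ve$ has winding number $\pm1$. With the proper orientation, the circulation is $2\pi\ve$. \qed

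\section{Closure of the bootstrap assumption}\label{sec-close}
We assume \eqref{boot} on $[0,s_1]$ and prove Proposition~\ref{prop-boot} in three lemmas.

\begin{lemma}
The bounds \eqref{b1} hold.
\end{lemma}
\begin{proof}
Fourier inversion at $y$, \eqref{boot} and \eqref{w2} give, for $j\le2$,
\[
|(h\nabla)^j\Psi(s,y)|\lap\beta\int|hp|^j\jb{p-P}^{-17/3}dp\lesssim\beta,
\]
because $h|P|\le\|u(t_0)\|_{L^\infty}\lesssim1$. By Lemma~\ref{lem-weight}, $\||\psi^\ve|^2\|_{\mathcal M}\lap1$. Lemma~\ref{lem-pot} then gives $|\nabla V^\ve|\lap1$, and $\nabla W=h\nabla V^\ve$.
\end{proof}

\begin{lemma}\label{lem-W}
For each $\zeta\in C_c^\infty(\R^3)$, uniformly in $y$, the function $f=W(s,\cdot)-W(s,y)$ satisfies
\[
|\wh{\zeta_yf}(\xi)|\lap h\jb\xi^{-7}.
\]
\end{lemma}
\begin{proof}
Choose a real $\wt\zeta\in C_c^\infty$ equal to $1$ on the support of $\zeta$, so that $\zeta_y|\Psi|^2=(\zeta_y\Psi)\overline{(\wt\zeta_y\Psi)}$. By Lemma~\ref{lem-window}, \eqref{w2} and $\beta\lesssim1$,
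\[
|\wh{\zeta_y|\Psi|^2}(\xi)|\lap\int\jb{p-P}^{-17/3}\jb{p-\xi-P}^{-17/3}dp\lesssim\jb\xi^{-17/3}.
\]
Thus $|\wh{\zeta_y\Delta f}(\xi)|\lap h^2\jb\xi^{-17/3}$ by \eqref{inner}.

We show that $|\wh{\zeta_yf}|\lap h\jb\xi^{-k}$ for all $\zeta$ and $k=0,\dots,7$. The case $k=0$ follows from $|\nabla W|\lap h$. The step from $k$ to $k+1$, for $k\le6$, follows from
\[
(1-\Delta)(\zeta_yf)=-\zeta_y\Delta f-2\dv(f\nabla\zeta_y)+(\zeta_y+\Delta\zeta_y)f. \qedhere
\]
\end{proof}

\begin{lemma}
The bound \eqref{b2} holds.
\end{lemma}
\begin{proof}
Fix $(s,y,p)$, let $\Xi$ be the packet \eqref{packet}, and let $\vartheta(s')=\int_0^{s'}W(s'',y(s''))\,ds''$. By \eqref{inner},
\[
\frac d{ds'}\Big(e^{i\vartheta}\int\Psi\overline\Xi\,dx\Big)=-ie^{i\vartheta}\int\big(W(s',x)-W(s',y(s'))\big)\Psi\overline\Xi\,dx .
\]
The modulus of the right side is $|\wh{g_{y(s')}\Psi(s')}(p)|$, where
\[
g=f\Gamma,\qquad f=W(s',y(s')+\cdot)-W(s',y(s')),\qquad \Gamma=\overline{e^{i(s'-s)\Delta/2}\chi}.
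\]
Let $\wt\chi\in C_c^\infty$ equal $1$ on the support of $\chi$. Lemma~\ref{lem-W} and $|f(z)|\lap h|z|$ give $|\wh{\wt\chi_zf}(\xi)|\lap h\jb z\jb\xi^{-7}$. Also $|\wh{\chi_z\Gamma}(\xi)|\lap\jb z^{-8}\jb\xi^{-7}$. Convolving these bounds, we get $[g]\lap h$.

By Lemma~\ref{lem-window} and \eqref{boot}, the derivative above is $O^*(h\,m(s',y(s'),p))$. Finally $m(s',y(s'),p)=m(s,y,p)$. Integration over $0\le s'\le s$ gives \eqref{b2}.
\end{proof}

\section{WKB estimates before the caustic}\label{sec-wkb}
This section proves Proposition~\ref{prop-wkb}. Following \cite{G}, let $\Phi$ solve $\partial_t\Phi+\frac12|\nabla\Phi|^2+V^\ve=0$ with $\Phi(0)=S_0$. Put $v=\nabla\Phi$ and $A=\psi^\ve e^{-i\Phi/\ve}$. Since $V^\ve$ is smooth, $\Phi$ remains smooth as long as $\nabla v$ is bounded. We have
\begin{equation}\label{grenier}
\partial_tv+v\cdot\nabla v+\kappa\nabla\Delta^{-1}|A|^2=0,\qquad \partial_tA+v\cdot\nabla A+\tfrac12A\dv v=\tfrac{i\ve}2\Delta A .
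\end{equation}
Write $A=ab$ and $\Phi=S+\sigma$. With $D_t=\partial_t+u\cdot\nabla$ and $\mathcal D\sigma=\nabla\log a\cdot\nabla\sigma+\frac12\Delta\sigma$, we get
\begin{subequations}\label{bs}
\begin{align}
&D_t\sigma+\tfrac12|\nabla\sigma|^2+\kappa\Delta^{-1}\big(\rho(|b|^2-1)\big)=0,&&\sigma(0)=0,\label{bs1}\\
&D_tb+\nabla\sigma\cdot\nabla b+b\,\mathcal D\sigma=\tfrac{i\ve}{2a}\Delta(ab),&&b(0)=1.
\end{align}
\end{subequations}

\subsection{Construction of the correctors}
The norms $\|\cdot\|_k$ are algebra norms up to constants, and $\|\nabla f\|_k\lesssim\ell^{-1}\|f\|_{k+1}$. By \eqref{symb},
\[
\|\rho\|_k\lesssim\tau^{-1},\qquad \|\mathcal D\sigma\|_k\lesssim\ell^{-1}\|\nabla\sigma\|_{k+1},\qquad \|a^{-1}\Delta(ab)\|_k\lesssim\ell^{-2}\|b\|_{k+2}.
\]

\begin{lemma}\label{lem-lin}
If $D_tf=g$ and $f(0)=0$, then
\[
\|f(t)\|_k\lesssim\int_0^t\|g\|_k\,dt',\qquad \tau(t)\|\nabla f(t)\|_k\lesssim\int_0^t\tau\|\nabla g\|_k\,dt'.
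\]
Moreover, $\|\nabla\Delta^{-1}(\rho g)\|_{k+1}\lesssim\|g\|_k$ for every $g$.
\end{lemma}
\begin{proof}
We have $f(t)=\int_0^tg(t')\circ Y_{t',t}\,dt'$. By \eqref{Ybd}, all derivatives of positive order of $y\mapsto\ell(t')^{-1}Y_{t',t}(\ell(t)y)$ are $O((\tau(t)/\tau(t'))^{1/2})=O(1)$. This gives the first estimate. For the second, use also $\|DY_{t',t}\|_k\lesssim\tau(t')/\tau(t)$.

Let $w(y)=\ell^{-1}\Delta^{-1}(\rho g)(\ell y)$. Lemma~\ref{lem-pot} gives $|\nabla w|\lesssim\|g\|_{L^\infty}$, and $\|\Delta w\|_{C^{k,1/2}}\lesssim\ell\tau^{-1}\|g\|_k\lesssim\|g\|_k$. The interior Schauder estimate on unit balls completes the proof.
\end{proof}

Insert the formal series $b=1+\sum_{j\ge1}\ve^jb_j$ and $\sigma=\sum_{j\ge1}\ve^j\sigma_j$ into \eqref{bs}.

\begin{lemma}\label{lem-corr}
We have $\sigma_1=0$. For all $j\ge1$ and $k\ge0$,
\[
\|b_j\|_k\lesssim\tau^{-2j},\qquad \|\nabla\sigma_j\|_k\lesssim\tau^{1-2j}.
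\]
\end{lemma}
\begin{proof}
At order $\ve^j$ we obtain the linear system
\[
D_t\sigma_j+2\kappa\Delta^{-1}(\rho\operatorname{Re}b_j)=f_j,\qquad D_tb_j+\mathcal D\sigma_j=g_j,
\]
with zero data, where
\begin{align*}
f_j&=-\sum_{0<l<j}\Big(\tfrac12\nabla\sigma_l\cdot\nabla\sigma_{j-l}+\kappa\Delta^{-1}(\rho\,b_l\overline{b_{j-l}})\Big),\\
g_j&=\tfrac i{2a}\Delta(ab_{j-1})-\sum_{0<l<j}\big(\nabla\sigma_l\cdot\nabla b_{j-l}+b_{j-l}\mathcal D\sigma_l\big),\qquad b_0=1.
\end{align*}
By Lemma~\ref{lem-lin} and Picard iteration, it has a unique smooth solution on $[0,T)$. For $j=1$, $f_1=0$ and $g_1$ is imaginary. Hence $\sigma_1=0$, $b_1$ is imaginary, and $\|b_1\|_k\lesssim\int_0^t\tau^{-3}\lesssim\tau^{-2}$.

For $j\ge2$, the induction hypothesis gives $\|\nabla f_j\|_k\lesssim\tau^{-2j}$ and $\|g_j\|_k\lesssim\tau^{-2j-1}$ for all $k$. Put $N_1=\tau^{7/4}\|b_j\|_k$ and $N_2=\tau\|\nabla\sigma_j\|_{k+1}$. Since $\tau$ decreases, Lemma~\ref{lem-lin} yields
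\[
N_1(t)\lesssim\tau^{7/4-2j}+\int_0^t\tau^{-3/4}N_2\,dt',\qquad N_2(t)\lesssim\tau^{2-2j}+\int_0^t\tau^{-3/4}N_1\,dt'.
\]
The function $\tau^{-3/4}$ is integrable, so Gronwall's lemma gives $N_1\lesssim\tau^{7/4-2j}$. The second inequality then gives $N_2\lesssim\tau^{2-2j}$.
\end{proof}

\subsection{Estimate of the remainder}
From now on $\tau\ge\ve^{1/2-\nu}$, so that $\ve\tau^{-2}\le\ve^{2\nu}$.

\begin{lemma}\label{lem-rem}
For each $k$ and all small $\ve$, the function $\Phi$ is smooth for $t\le T-\ve^{1/2-\nu}$, and
\[
\|b-1\|_k\lesssim\ve\tau^{-2},\qquad\|\nabla\sigma\|_k\lesssim\ve^2\tau^{-3}.
\]
\end{lemma}
\begin{proof}
Let $l=k+3$, $A^N=a\sum_{j\le N}\ve^jb_j$ and $v^N=u+\sum_{2\le j\le N}\ve^j\nabla\sigma_j$. By Lemma~\ref{lem-corr}, $(A^N,v^N)$ solves \eqref{grenier} up to errors whose $\|\cdot\|_{l+1}$ norms are at most $C_{N,l}\tau^{-3/2}(\ve\tau^{-2})^{N+1}$. For $\ve$ small depending on $N$ and $l$,
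\begin{equation}\label{app}
|\nabla^jA^N|\le C_l\,a\ell^{-j},\qquad|\nabla^{j+1}v^N|\le C_l\tau^{-1}\ell^{-j}\qquad(j\le l+2).
\end{equation}
Here and below, $C_l$ is independent of $N$.

Up to those errors, $\wt A=A-A^N$ and $\wt v=v-v^N$ satisfy
\begin{align*}
&\partial_t\wt v+v\cdot\nabla\wt v+\wt v\cdot\nabla v^N+\kappa\nabla\Delta^{-1}\big(2\operatorname{Re}(\overline{A^N}\wt A)+|\wt A|^2\big)=0,\\
&\partial_t\wt A+v\cdot\nabla\wt A+\tfrac12\wt A\dv v+\wt v\cdot\nabla A^N+\tfrac12A^N\dv\wt v=\tfrac{i\ve}2\Delta\wt A,
\end{align*}
with zero data. Set $|f|_l^2=\sum_{j\le l}\ell^{2j}\|\nabla^jf\|_{L^2}^2$. We claim that
\begin{equation}\label{trace}
|\nabla\Delta^{-1}(\overline{A^N}\wt A)|_{l+1}\le C_l|\wt A|_l .
\end{equation}
The terms with $j\ge1$ are bounded by $C_l\ell\tau^{-1/2}|\wt A|_l$. The term with $j=0$ follows by duality from $|A^N|\le C_la$ and
\[
\int\rho\varphi^2=\int\varphi^2-2\int\varphi\nabla\varphi\cdot\nabla\Delta^{-1}\rho\lesssim\|\varphi\|_{H^1}^2,
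\]
where we used that $\nabla\Delta^{-1}\rho$ is bounded.

We now perform the $L^2$ energy estimates. The operator $i\ve\Delta$ is skew-adjoint, and the weights $\ell^{2j}$ decrease in time. By \eqref{app}, the terms containing $v^N$, including commutators, contribute the growth rate $C_l/\tau$. The two terms containing $A^N$ in the second equation are bounded by $C_l\tau^{-1/2}\ell^{-1}|\wt v|_{l+1}=C_l\tau^{-2}|\wt v|_{l+1}$. The quadratic terms are handled by the usual product and commutator estimates in $H^l\times H^{l+1}$, at the cost of a fixed power of $\ell^{-1}\le\ve^{-1}$. With \eqref{trace}, the quantity $\mathcal E=|\wt A|_l+\tau^{-1}|\wt v|_{l+1}$ therefore satisfies
\[
\frac{d\mathcal E}{dt}\le\frac{C_l}\tau\mathcal E+\ve^{-C_l}\mathcal E^2+C_{N,l}\,\ve^{2\nu N-2}.
\]
As long as $\mathcal E\le\ve^{C_l}$, this gives $\mathcal E\le C'_{N,l}\ve^{2\nu N-2-C_l}$. Taking $N$ large, we conclude by continuity that $\mathcal E$ is smaller than any prescribed power of $\ve$ on the whole interval. In particular $\nabla v$ stays bounded. The Sobolev embedding, \eqref{symb} and Lemma~\ref{lem-corr} give the result.
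\end{proof}

\subsection{Estimate of the phase}
The current of $\psi^\ve$ is $|\psi^\ve|^2u+\rho g$, where $g=|b|^2\nabla\sigma+\ve\operatorname{Im}(\overline b\nabla b)$. By Lemma~\ref{lem-rem}, $|g|\lesssim\ve^2\tau^{-7/2}$. The difference $\varrho=|\psi^\ve|^2-\rho$ solves $\partial_t\varrho+\dv(\varrho u)=-\dv(\rho g)$ with zero data. The map $Y_{t,t'}$ pushes $\rho(t')$ forward to $\rho(t)$. Hence, by \eqref{Ybd}, for $\varphi\in W^{1,1}(\T^3)$,
\[
\Big|\int\varphi\,\varrho(t)\Big|=\Big|\int_0^t\!\!\int\nabla(\varphi\circ Y_{t,t'})\cdot(\rho g)(t')\,dx\,dt'\Big|\lesssim\ve^2\tau^{-5/2}\int|\nabla\varphi|\,\rho(t).
\]
Taking $\varphi=G(x-\cdot)$ and using Lemma~\ref{lem-pot}, we get $|V^\ve-V|\lesssim\ve^2\tau^{-5/2}$.

The last term of \eqref{bs1} is $V^\ve-V$. Therefore
\[
|\sigma|\lesssim\int_0^t(\ve^4\tau^{-6}+\ve^2\tau^{-5/2})\,dt'\lesssim\ve^2\tau^{-3/2}.
\]
With Lemma~\ref{lem-rem}, this gives $\|\sigma/\ve\|_k\lesssim\ve\tau^{-3/2}$. Since $1+r=be^{i\sigma/\ve}$, Proposition~\ref{prop-wkb} follows. \qed

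\section{Pressureless Euler-Poisson system}\label{sec-ep}
Here we prove the regularity of the flow used in Section~\ref{sec-est}, together with the following result. We use the $C^\infty$ topology for $(a_0,S_0)$ and locally uniform convergence for $\kappa$. Local existence and continuous dependence for smooth solutions of \eqref{EP} are standard.

\begin{theorem}\label{thm-open}
The set of $(a_0,S_0,\kappa)$ having a cusp crossing is open. It contains
\begin{enumerate}[(i)]
\item $(a_0,LS_0,\kappa)$ for all large $L$, where $a_0$ and $\kappa$ are arbitrary and $S_0$ belongs to a fixed open dense subset of $C^\infty(\T^3)$; in this case $H$ is positive definite;
\item $(1,S_0(x_1),1)$ whenever all global minima of $S_0''$ are nondegenerate.
\end{enumerate}
\end{theorem}

\subsection{Regularity of the flow map}
We call a smooth solution on $[0,T')$ \emph{$B$-regular} if $T'\le B$ and, for $t<T'$,
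\begin{equation}\label{reg}
\begin{gathered}
\|X\|_{C^3}+\|\dot X\|_{C^3}\le B,\qquad J\ge(T'-t)/B,\qquad|\adj DX|\ge1/B,\\
|X(t,q)-X(t,q')|\ge\min\{|q-q'|,1\}^3/B.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-nbhd}
Consider a solution with a cusp crossing at time $T$. There are $c>0$ and an open ball $\mathcal O\subset C^3\times C^3$ centered at $(X,\dot X)(T)$ with the following property. Let $(X_1,X_2)\in\mathcal O$ satisfy $J:=\det DX_1\ge0$, and put $\dot J=\operatorname{tr}(DX_2\adj DX_1)$. Then \textup{(A2)} holds at the zeros of $J$, and
\[
\dot J\le-c\ \text{ where }J\le c,\qquad|\adj DX_1|\ge c,\qquad|X_1(q)-X_1(q')|\ge c\min\{|q-q'|,1\}^3 .
\]
In particular, the solution is $B$-regular on $[0,T)$ for some $B$.
\end{lemma}
\begin{proof}
All assertions about $\mathcal O$ except the cubic bound follow from (A2) by compactness. Near a zero $q_*$ of $J(T,\cdot)$, use the chart \eqref{chart}. For the map $X(T)$ at the point $q_*$, the vector $\partial q/\partial z_1$ spans the kernel of the differential, and $J$ and $\nabla J$ vanish. So $\partial_{z_1}^3Z>0$ there, by (A2). Thus $\partial_{z_1}Z\ge0$ and $\partial_{z_1}^3Z\ge c$ on a fixed neighborhood, for all the maps under consideration. Taylor's formula for $\partial_{z_1}Z$ at the midpoint gives
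\[
|Z(z_1,z')-Z(\zeta_1,z')|\ge c|z_1-\zeta_1|^3/24 .
\]
Since $Z$ is Lipschitz, the cubic bound holds near $q_*$. Away from the zeros the maps are locally bi-Lipschitz, so the bound holds whenever $|q-q'|$ is small.

In particular $X(T)$ is locally injective. By invariance of domain it is a proper local homeomorphism of $\R^3$, hence a homeomorphism. The bound for the remaining pairs $q,q'$ follows by compactness, after shrinking $\mathcal O$. For $t$ close to $T$, we obtain $J\ge c(T-t)$ by integrating $\dot J\le-c$.
\end{proof}

\begin{lemma}\label{lem-tame}
For a $B$-regular solution and $k\ge1$,
\[
\|\nabla V\circ X\|_{C^k}\le C(1+\|X\|_{C^{k+1}}),
\]
where $C$ depends only on $k$, $B$, $|\kappa(t)|$ and $\|a_0\|_{C^k}$.
\end{lemma}
\begin{proof}
Fix $t$ and let $\Lambda=(1+\|DX\|_{C^k})^{1/k}$. Call $f$ \emph{tame} if $|\nabla^jf|\lesssim\Lambda^j$ for $j\le k$. By interpolation, $DX$ is tame. Tameness is preserved by products, by composition with fixed smooth functions, and by the changes of variables \eqref{chart}. It suffices to show that $\int\nabla G(X(q)-X(q'))a_0^2(q')\,dq'$ is tame.

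Split $a_0^2$ into finitely many pieces with small supports. For $q$ away from the support of a piece, its contribution is tame by the last bound in \eqref{reg}. For $q$ near the support, we may replace $\nabla G$ by $\mathcal K(x)=x/(4\pi|x|^3)$ and work in a cube of one chart. We are left with
\[
F(z)=\int\mathcal K\big(Z(z)-Z(\zeta),z'-\zeta'\big)f(\zeta)\,d\zeta,
\]
where $f$ and $\nabla Z$ are tame and $f$ has compact support.

We first record an identity. Let $E$ be curl-free and $F(z)=E(Z(z),z')$. The chain rule gives $\partial_1E_j=\partial_{z_j}F_1-\partial_{z_j}Z\,\partial_1E_1$ for $j=2,3$, and
\[
(1+|\nabla'Z|^2)\,\partial_1E_1=\dv E-\sum_{j=2,3}(\partial_{z_j}F_j-\partial_{z_j}Z\,\partial_{z_j}F_1).
\]
Here $\nabla'=\nabla_{z'}$. Thus, for universal smooth functions $\mathbf A$ and $\mathbf b$,
\begin{equation}\label{normal}
\partial_{z_1}F=\partial_{z_1}Z\,\mathbf A(\nabla'Z)\nabla'F+(\partial_{z_1}Z\,\dv E)\,\mathbf b(\nabla'Z).
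\end{equation}
For our $F$ we have $\partial_{z_1}Z\dv E=f$. By induction on the number of $z_1$-derivatives, it is enough to prove $|\nabla'^jF|\lesssim\Lambda^j$ for $j\le k$.

Write $F(z)=\int g_{\zeta_1}\big(Z(z)-Z(\zeta_1,z'),z'\big)\,d\zeta_1$, where
\[
g_{\zeta_1}(d,z')=\int_{\R^2}\mathcal K\big(d+Z(\zeta_1,z')-Z(\zeta_1,z'-\eta),\eta\big)f(\zeta_1,z'-\eta)\,d\eta .
\]
The argument of $\mathcal K$ has length comparable to $|d|+|\eta|$. Its $z'$-derivatives of order $1\le j\le k$ are $O(|\eta|\Lambda^j)$. Hence
\[
|\nabla'^jg_{\zeta_1}|\lesssim\Lambda^j\int_{|\eta|\lesssim1}(|d|+|\eta|)^{-2}d\eta\lesssim\Lambda^j\log(2+|d|^{-1}).
\]
For $d\ne0$, $g_{\zeta_1}$ is the field of a single layer, evaluated off the layer at the point $(d+Z(\zeta_1,z'),z')$. So \eqref{normal} applies and gives $\partial_dg_{\zeta_1}=\mathbf A(\nabla'Z(\zeta_1,z'))\nabla'g_{\zeta_1}$. The same bound therefore holds for all derivatives of order $j\le k$ in $(d,z')$. By \eqref{reg}, $|Z(z)-Z(\zeta_1,z')|\gtrsim|z_1-\zeta_1|^3$. The logarithm is thus integrable in $\zeta_1$, and the chain rule gives $|\nabla'^jF|\lesssim\Lambda^j$.
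\end{proof}

Lemma~\ref{lem-tame} loses one derivative. We compensate with singular estimates at high order followed by a descent, a strategy familiar from \cite{Ch}.

\begin{proposition}\label{prop-smooth}
For a $B$-regular solution, $X$, $\dot X$ and $\ddot X$ are bounded in every $C^k$ on $[0,T')$. The bound depends only on $k$, $B$, $\sup_{[0,T']}|\kappa|$ and finitely many derivatives of $a_0$ and $S_0$.
\end{proposition}
\begin{proof}
In this proof $\tau=T'-t$. The computation in Lemma~\ref{lem-cl}, using only \eqref{reg}, gives
\[
|\nabla u|+\rho\lesssim\tau^{-1},\qquad|\nabla^2u|+|\nabla\rho|\lesssim\tau^{-5/2}.
\]
For $t'\le t$, it also gives $|DY_{t,t'}|\lesssim1$ and $|DY_{t',t}|+\det DY_{t',t}\lesssim\tau(t')/\tau(t)$.

\emph{Step 1.} Let $k\ge3$ and differentiate \eqref{EP}. View $\nabla^{k+1}S$ as a covariant tensor and $\nabla^{k-1}\rho$ as a covariant tensor density. With $\mathcal L_u$ the Lie derivative, and $\star$ denoting bilinear expressions with constant coefficients,
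\begin{align*}
(\partial_t+\mathcal L_u)\nabla^{k+1}S&=-\nabla^{k+1}V+\sum_{j=2}^{k-1}\nabla^ju\star\nabla^{k+1-j}u,\\
(\partial_t+\mathcal L_u)\nabla^{k-1}\rho&=\rho\star\nabla^ku+\sum_{j=2}^{k-1}\nabla^ju\star\nabla^{k-j}\rho .
\end{align*}
By the Gagliardo-Nirenberg inequality, the two sums are bounded in $L^2$ by $C\tau^{-5/2}\|\nabla^{k-1}u\|_{L^2}$ and $C\tau^{-5/2}(\|\nabla^{k-1}u\|_{L^2}+\|\nabla^{k-2}\rho\|_{L^2})$, respectively. Also $\|\nabla^{k+1}V\|_{L^2}\lesssim\|\nabla^{k-1}\rho\|_{L^2}$. In both equations the propagator from $t'$ to $t$ is the pullback by $Y_{t',t}$, whose norm on $L^2$ is $O((\tau(t')/\tau(t))^{k+1})$. Thus
\[
N_k=\tau^{k+1}\big(\|\nabla^ku\|_{L^2}+\tau^{1/2}\|\nabla^{k-1}\rho\|_{L^2}\big)
\]
satisfies
\[
N_k(t)\lesssim1+\int_0^t(\tau^{-1/2}N_k+\tau^{-3/2}N_{k-1})\,dt'.
\]
Since $N_2\lesssim1$, Gronwall's lemma and induction give $N_k\lesssim\tau^{1-k/2}$. Hence $\|\nabla^ku\|_{L^2}\lesssim\tau^{-3k/2}$.

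\emph{Step 2.} By the Sobolev embedding, $\|\nabla u\|_{C^l}\lesssim\tau^{-3(l+3)/2}$. Interpolating with $|\nabla u|\lesssim\tau^{-1}$ and taking $l$ large, we get $|\nabla^ju|\lesssim\tau^{-1-7(j-1)/4}$ for all $j\ge1$.

Differentiate $\dot X=u\circ X$ $k$ times. The linear part $(Du\circ X)\nabla^kX$ has the bounded propagator $DY_{t,t'}$. By induction on $k$, the other terms are $O(\tau^{-1-7(k-1)/4})$, and so $\|X\|_{C^k}\lesssim\tau^{-7(k-1)/4}$.

\emph{Step 3.} Suppose that $\|X\|_{C^{k+1}}\lesssim\tau^{-p}$ with $p>0$. Lemma~\ref{lem-tame} gives $\|\ddot X\|_{C^k}\lesssim\tau^{-p}$. Hence $\|X\|_{C^k}\lesssim\tau^{2-p}$ if $p>2$, and $\|X\|_{C^k}\lesssim1$ if $p<2$. By Step 2, $\|X\|_{C^{8l}}\lesssim\tau^{-(14l-1)}$. After $7l$ iterations we obtain $\|X\|_{C^l}\lesssim1$, for every $l$. The bounds for $\ddot X$ and $\dot X$ follow from Lemma~\ref{lem-tame}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-open}}
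Fix a reference solution with a cusp crossing at $T$, and take $\mathcal O$, $c$, $B$ from Lemma~\ref{lem-nbhd}. Let $\eta>0$ be small and $t_1=T-\eta$. The constants $C$ below do not depend on $\eta$.

If the data are close enough to the reference data, their solution exists on $[0,t_1]$ and satisfies \eqref{reg} there, with $T$ and $2B$ in place of $T'$ and $B$. Moreover, $(X,\dot X)(t_1)$ is within $C\eta$ of the center of $\mathcal O$, and $\min J(t_1)\le C\eta$.

Let $[t_1,T')$ be the maximal interval on which this solution is smooth and $(X,\dot X)\in\mathcal O$. There $J>0$, and $\dot J\le-c$ whenever $J\le c$. Hence $J\ge c\min\{T'-t,1\}$, and so $T'-t_1\le C\eta$. It follows that $T'-t\le C(T-t)$ on $[0,t_1]$. The solution is therefore $B'$-regular on $[0,T')$, with $B'$ independent of $\eta$.

By Proposition~\ref{prop-smooth}, $(X,\dot X)$ extends to $T'$ in every $C^k$. On $[t_1,T']$ it stays within $C\eta$ of the center of $\mathcal O$, so it lies in $\mathcal O$ if $\eta$ is small. If $J(T',\cdot)$ had no zero, the solution would continue inside $\mathcal O$, contrary to the choice of $T'$. Thus (A1) holds at $T'$, and (A2) follows from Lemma~\ref{lem-nbhd}. This proves openness. Since $\mathcal O$ can be taken arbitrarily small, positive definiteness of $H$ at all zeros is preserved as well.

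For (i), rescaling time by $L$ turns $(a_0,LS_0,\kappa)$ into $(a_0,S_0,L^{-2}\kappa(\cdot/L))$. By openness it suffices to treat $\kappa=0$, where $J=\det(I+t\nabla^2S_0)$. Suppose that $(q,\omega)\mapsto\nabla^2S_0(q)(\omega,\omega)$ is a Morse function on $\T^3\times\mathbb S^2$. Then the least eigenvalue of $\nabla^2S_0$ has a negative minimum. At each minimum point it is simple and has positive definite Hessian. This gives (A1), (A2) and $H>0$. The Morse condition is open. It is dense by parametric transversality, because the differential of this function at any given point can be prescribed freely by varying $S_0$.

For (ii), the flow is planar and $\ddot J=-(\rho-1)J=J-1$. Hence $J=1+S_0''(q_1)\sinh t$, and (A1) and (A2) follow. \qed

\section{Appendix}

\subsection{Reduction to a planar wave}
Let $J(t_0,q)\lap h^2$. In this subsection and the next, we drop the subscript $q$ from $\lambda_q,n_q,\ee_q$, and we evaluate $X$ and $J$ at time $t_0$.

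\begin{lemma}\label{lem-planar}
The numbers $\lambda$ and $\phi''''$ are bounded above and below by positive constants, and $\phi''\gtrsim M$ on $\R$. Define $F:\R\to\mathbb C$ by
\[
F(-\phi'(w))=a_0(q)\big(\lambda\phi''(w)\big)^{-1/2}e^{i(\phi(w)-w\phi'(w))}.
\]
Then $f_q(\eta)=F(n\cdot\eta)(1+r_0(y_0+\eta))+O^*(h)$ for $|\eta|\le4M^2$.
\end{lemma}
\begin{proof}
As $\ve\to0$, the point $(t_0,q)$ approaches the zero set of $J$. So (A2) gives the bounds for $\lambda$ and $\phi''''$. Since $|\nabla J(q)|\lesssim J(q)^{1/2}\lap h$, the coefficients of $\phi$ are $O^*(1)$, and $\phi''$ is minimal at some $w=O^*(1)$. At that point $\phi''(w)=J(q+hw\ee)/(\lambda h^2)+O^*(h)\gtrsim M$, by \eqref{geom}.

The singular value decomposition gives $\adj DX(q)=-\lambda\,\ee\otimes n+O(J)$. The matrix $J\,Du=D\dot X\adj DX$ is symmetric and has trace $-\lambda$. It follows that $D\dot X(q)\ee=n+O(J)$.

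For $0\le\vartheta\le1$, let $\wt q(\vartheta)$ be the label of the point $h^3(y_0+\vartheta\eta)$. By \eqref{geom}, $|\wt q-q|\lap h$ and $J(\wt q)\gtrsim h^2$. Define $w(\vartheta)$ by
\[
w(0)=0,\qquad w'=-\lambda h^2J(\wt q)^{-1}\,n\cdot\eta .
\]
Then $\wt q\,'=h^3J(\wt q)^{-1}\adj DX(\wt q)\,\eta=hw'\ee+O^*(h^2)$, so $\wt q=q+hw\ee+O^*(h^2)$. Taylor's formula yields
\[
J(\wt q)=\lambda h^2\big(\phi''(w)+O^*(h)\big),\qquad U(y_0+\vartheta\eta)-p_0=wn+O^*(h).
\]
The first relation gives $\frac d{d\vartheta}\phi'(w)=-n\cdot\eta+O^*(h)$. Hence $w=w_0(\vartheta\,n\cdot\eta)+O^*(h)$, where $w_0$ is the inverse function of $-\phi'$. Put $\xi=n\cdot\eta$. Integrating the second relation, we obtain
\[
\Sigma(y_0+\eta)-\Sigma(y_0)-p_0\cdot\eta=\int_0^\xi w_0+O^*(h)=\xi w_0(\xi)+\phi(w_0(\xi))+O^*(h).
\]
Finally, at $\vartheta=1$,
\[
\alpha(y_0+\eta)=ha_0(\wt q)J(\wt q)^{-1/2}=a_0(q)\big(\lambda\phi''(w_0(\xi))\big)^{-1/2}+O^*(h). \qedhere
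\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop-free}}
Rotate coordinates so that $n$ is the first axis. We start from the oscillatory integral
\[
(e^{is\Delta/2}f_q)(\eta)=(2\pi is)^{-3/2}\int e^{i|\eta-\xi|^2/2s}f_q(\xi)\,d\xi .
\]
Let $\zeta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and insert the cutoff $\prod_{j=1}^3\zeta(\xi_j/M^2)$. On $|\xi|\ge M^2$, the gradient of the total phase is
\[
(\xi-\eta)/s+U(y_0+\xi)-p_0,
\]
which has length $\gtrsim|\xi|^{1/2}$ by \eqref{data2}. The higher derivatives of the phase, and all derivatives of the amplitude, are bounded by \eqref{data1}. Eight integrations by parts show that the cutoff produces an error $O(M^{-1})$.

On the support of the cutoff we use Lemma~\ref{lem-planar}. Its error term contributes $O^*(h)$. For the term containing $r_0$, we integrate first in $(\xi_2,\xi_3)$. For $g\in C_c^\infty(\R^2)$, scaling and three integrations by parts give
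\[
\|e^{is\Delta/2}g\|_{L^\infty}\lesssim\sum_{j\le3}s^{j/2}\|\nabla^jg\|_{L^\infty}.
\]
By \eqref{data1} and $|F|\lesssim M^{-1/2}$, this term is bounded by $CM^{-2}s^{-1/2}\int_{|\xi_1|\le2M^2}|F|\lesssim M^{-1}$.

The remaining term is a product. Its factor in $(\xi_2,\xi_3)$ is $1+O(sM^{-4})$, by the Fourier transform. In the other factor we substitute $\xi_1=-\phi'(w)$. Put
\[
\varphi(w)=\phi(w)-\tfrac12sw^2+w\eta_1,\qquad \omega=\phi''/s=1+\varphi''/s\gtrsim1 .
\]
Since $(\eta_1+\phi')^2/2s+\phi-w\phi'=\varphi+\varphi'^2/2s$, this factor equals
\begin{equation}\label{fresnel}
\frac{a_0(q)e^{-i\pi/4}}{\sqrt{2\pi\lambda}}\int e^{i(\varphi+\varphi'^2/2s)}\,\omega^{1/2}\,\zeta(-\phi'/M^2)\,dw .
\end{equation}

For $1\le L\le M^{1/4}$, let $E_L=\{|\varphi'|\le L\}$. The polynomial $\varphi'$ is cubic, with leading coefficient comparable to $1$. Hence $E_L$ has at most three components, $|E_L|\lesssim L^{1/3}$, and $\int_{E_L}|\varphi''|\le6L$.

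The phase in \eqref{fresnel} has derivative $\varphi'\omega$. Off $E_L$, the function $(\varphi'\omega^{1/2})^{-1}$ is $O(L^{-1})$. It has a bounded number of intervals of monotonicity, because $\varphi'^2\omega$ is a polynomial of degree eight. The cutoff has bounded variation, because $\phi'$ is monotone. One integration by parts shows that the complement of $E_L$ contributes $O(L^{-1})$ to \eqref{fresnel}. The same holds for $\int e^{i\varphi}dw$. Taking $L=1$, we see that $\int e^{i\varphi}dw=O(1)$.

As in Lemma~\ref{lem-nbhd}, $|\phi'(w)|\gtrsim|w|^3$. On $E_L$ we also have $|\phi'|\le s|w|+2M$. Thus $|\phi'|\lesssim M^{3/2}$ there, and the cutoff equals $1$. Since $|\omega^{1/2}-1|\le|\varphi''|/s$,
\[
\int_{E_L}\big|e^{i\varphi'^2/2s}\omega^{1/2}-1\big|\,dw\lesssim L^{7/3}/M.
\]
The choice $L=M^{1/4}$ completes the proof. \qed

\subsection{A zero of the Pearcey function}
The zeros of $\Pe$ are classical. We include a proof of the fact that we use.

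\begin{lemma}\label{lem-zero}
There is a smoothly embedded closed disc $D\subset\{A<0\}$ such that $\Pe$ does not vanish on $\partial D$ and has winding number $\pm1$ along it.
\end{lemma}
\begin{proof}
We have $\Pe(-2R^2,b/R)=R\int e^{iR^4(w^4-2w^2)}e^{ibw}dw$. The stationary points are $0$ and $\pm1$. Uniformly for bounded $b$, as $R\to\infty$,
\[
\Pe(-2R^2,b/R)=\sqrt{\pi/2}\,e^{-i\pi/4}R^{-1}\big(1+i\sqrt2\,e^{-iR^4}\cos b+o(1)\big).
\]
The map $(\vartheta,b)\mapsto1+i\sqrt2e^{-i\vartheta}\cos b$ vanishes at $(2\pi j-\pi/2,\pi/4)$ for every integer $j$. Its partial derivatives there are $i$ and $1$, so these zeros are nondegenerate. Take a disc of small fixed radius around one of them, with $j$ large, and set $R=\vartheta^{1/4}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} T. Alazard and R. Carles, Semi-classical limit of Schr\"odinger-Poisson equations in space dimension $n\ge3$, \emph{J. Differential Equations} 233 (2007).
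\bibitem{ASZ} V. I. Arnold, S. F. Shandarin and Ya. B. Zeldovich, The large scale structure of the universe I, \emph{Geophys. Astrophys. Fluid Dyn.} 20 (1982).
\bibitem{BKK} J. Bae, Y. Kim and B. Kwon, Delta-shock for the pressureless Euler-Poisson system, arXiv:2407.15669.
\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, Formation of shocks for 2D isentropic compressible Euler, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{C1} R. Carles, On the semi-classical limit for the nonlinear Schr\"odinger equation, arXiv:math/0612518.
\bibitem{C2} R. Carles, \emph{Semi-classical analysis for nonlinear Schr\"odinger equations}, World Scientific, 2008.
\bibitem{CM} R. Carles and S. Masaki, Semiclassical analysis for Hartree equation, arXiv:0712.1679.
\bibitem{CG} S. Chaturvedi and C. Graham, The inviscid limit of viscous Burgers at nondegenerate shock formation, \emph{Ann. PDE} 9 (2023).
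\bibitem{Ch} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, European Mathematical Society, 2007.
\bibitem{DGKM} B. Dubrovin, T. Grava, C. Klein and A. Moro, On critical behaviour in systems of Hamiltonian partial differential equations, \emph{J. Nonlinear Sci.} 25 (2015).
\bibitem{D} J. J. Duistermaat, Oscillatory integrals, Lagrange immersions and unfolding of singularities, \emph{Comm. Pure Appl. Math.} 27 (1974).
\bibitem{GU} A. Gough and C. Uhlemann, Making (dark matter) waves: Untangling wave interference for multi-streaming dark matter, arXiv:2206.11918.
\bibitem{G} E. Grenier, Semiclassical limit of the nonlinear Schr\"odinger equation in small time, \emph{Proc. Amer. Math. Soc.} 126 (1998).
\bibitem{Gr} K. Gr\"ochenig, \emph{Foundations of time-frequency analysis}, Birkh\"auser, 2001.
\bibitem{KKI} K. Kato, M. Kobayashi and S. Ito, Estimates on modulation spaces for Schr\"odinger evolution operators with quadratic and sub-quadratic potentials, \emph{J. Funct. Anal.} 266 (2014).
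\bibitem{LP} P.-L. Lions and T. Paul, Sur les mesures de Wigner, \emph{Rev. Mat. Iberoamericana} 9 (1993).
\bibitem{LT} H. Liu and E. Tadmor, Semiclassical limit of the nonlinear Schr\"odinger-Poisson equation with subcritical initial data, \emph{Methods Appl. Anal.} 9 (2002).
\bibitem{MM} P. A. Markowich and N. J. Mauser, The classical limit of a self-consistent quantum-Vlasov equation in 3D, \emph{Math. Models Methods Appl. Sci.} 3 (1993).
\bibitem{Ma} S. Masaki, Large time WKB approximation for multi-dimensional semiclassical Schr\"odinger-Poisson system, arXiv:0906.2296.
\bibitem{P} T. Pearcey, The structure of an electromagnetic field in the neighbourhood of a cusp of a caustic, \emph{Philos. Mag.} 37 (1946).
\bibitem{PMO} R. Plestid, P. Mahon and D. H. J. O'Dell, Violent relaxation in quantum fluids with long-range interactions, arXiv:1610.01582.
\bibitem{WK} L. M. Widrow and N. Kaiser, Using the Schr\"odinger equation to simulate collisionless matter, \emph{Astrophys. J. Lett.} 416 (1993).
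\bibitem{Z} P. Zhang, Wigner measure and the semiclassical limit of Schr\"odinger-Poisson equations, \emph{SIAM J. Math. Anal.} 34 (2002).
\bibitem{ZZM} P. Zhang, Y. Zheng and N. J. Mauser, The limit from the Schr\"odinger-Poisson to the Vlasov-Poisson equations with general data in one dimension, \emph{Comm. Pure Appl. Math.} 55 (2002).
\end{thebibliography}

\end{document}
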